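# Products with the weak Hilbert property, and the alternating analogue of Shafarevich's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bary-Soroker removed a constant field obstruction to Hilbert irreducibility by using several independent specializations of a cover in place of one. We use this idea to prove that the weak Hilbert property is preserved by products of normal varieties over every field of characteristic zero. Using a construction of functions on curves, we also prove that every curve over such a field has a map to $\mathbb P^1$ whose arithmetic and geometric monodromy groups are both alternating. It follows that the compositum of all alternating extensions of $\mathbb Q$ is pseudo algebraically closed and has free absolute Galois group, which answers a question of Fried. It also follows that $\mathbb Q$ has a pseudo algebraically closed Galois extension with two-generated Galois group, which answers a question of Bary-Soroker, Fehm and Petersen.

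## 1. Introduction

Throughout, $K$ is a field of characteristic zero and $G_K$ is its absolute Galois group. A *variety* is an integral separated $K$-scheme of finite type. A *cover* is a finite surjective morphism of normal varieties. It is *ramified* if it is not étale.

### 1.1. The product problem

Let $X$ be a normal variety. A subset of $X(K)$ is *strongly thin* if it is contained in
$$D(K)\cup\pi_1(Z_1(K))\cup\dots\cup\pi_m(Z_m(K))$$
for a proper closed subset $D\subset X$ and finitely many ramified covers $\pi_i\colon Z_i\to X$. Following Corvaja and Zannier [CZ], $X$ has the *weak Hilbert property* (WHP) if $X(K)$ is not strongly thin. Allowing all covers of degree greater than one gives the usual Hilbert property.

Serre asked whether the Hilbert property is preserved by products. This was proved in [BFP1]. For WHP, the best previous results are the following.

* Corvaja, Demeio, Javanpeykar, Lombardo and Zannier [CDJLZ, Theorem 1.9] proved the product theorem for smooth proper varieties over finitely generated fields.
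* Luger [Lu] extended it to near-integral points on quasi-projective schemes over arithmetic bases.
* The mixed fibration theorems of Javanpeykar [Ja] and Petersen [Pe] apply when one factor has the full Hilbert property.

The first two results rely on the Chevalley–Weil theorem, which is unavailable over general fields. The case of a general field is stated as open in [BFP3, after Corollary 3.5]. We settle it with no smoothness, properness or integrality hypothesis.

**Theorem A.** *Let $X,Y$ be normal varieties over any field $K$ of characteristic zero. If $\Sigma\subseteq X(K)$ and $T\subseteq Y(K)$ are not strongly thin, then $\Sigma\times T$ is not strongly thin in $X\times Y$. In particular, if $X$ and $Y$ have WHP, so does $X\times Y$.*

### 1.2. Alternating extensions

A field $L$ is *pseudo algebraically closed* (PAC) if every geometrically integral $L$-variety has an $L$-point. Using a PAC Galois extension of $\mathbb Q$, Fried and Völklein [FV] obtained an exact sequence
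$$1\to\widehat F_\omega\to G_{\mathbb Q}\to\prod_{n\ge2}S_n\to1,$$
where $\widehat F_\omega$ is the free profinite group of countably infinite rank.

Let $K^{\rm alt}$ be the compositum of all Galois extensions of $K$ with group $A_n$, $n\ge5$. As an analogue of Shafarevich's conjecture on $\mathbb Q^{\rm ab}$, Fried [Fr, abstract and §1.2.3] asked whether $\mathbb Q^{\rm alt}$ has absolute Galois group $\widehat F_\omega$, and whether it is PAC. He observed that it would suffice to give every curve over $\mathbb Q$ a map to $\mathbb P^1$ with arithmetic and geometric monodromy $A_n$ for some $n\ge5$.

Over $\mathbb C$, maps with monodromy $A_n$ exist on the general curve of genus $g\ge4$ for $n\ge2g+1$ (Magaard–Völklein [MV]), and on every curve for $n\ge12g+4$ (Artebani–Pirola [AP]). The maps in [AP] have only odd ramification indices. Fried showed that many curves over $\mathbb Q$ have no such map defined over $\mathbb Q$.

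A related problem concerns *small* extensions, meaning algebraic extensions with finitely many subextensions of each finite degree. Bary-Soroker, Fehm and Petersen constructed a small non-Galois PAC extension of $\mathbb Q$ and asked whether a small Galois one exists [BFP3, Lemma 5.7 and Question 5.9].

We answer all these questions affirmatively.

**Theorem B.** *Let $C$ be a smooth projective geometrically integral curve over any field $K$ of characteristic zero. For infinitely many $n$ there is a $K$-morphism $f\colon C\to\mathbb P^1$ of degree $n$ whose arithmetic and geometric monodromy groups are both $A_n$.*

**Theorem C.** *Let $K$ be a countable Hilbertian field of characteristic zero, for example $\mathbb Q$.*

1. *There is a PAC Galois extension $L/K$ with $\operatorname{Gal}(L/K)\cong\prod_{n\ge5}A_n$. This group is topologically generated by two elements, so $L/K$ is small. Moreover $G_L\cong\widehat F_\omega$, giving an exact sequence*
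$$1\to\widehat F_\omega\to G_K\to\prod_{n\ge5}A_n\to1.$$
2. *The field $K^{\rm alt}$ is PAC and Hilbertian, and its absolute Galois group is $\widehat F_\omega$.*

### 1.3. The method

In [BS], a specialization of a cover can fail because its residue field meets a fixed finite extension of the constants. Bary-Soroker specializes many copies of the cover independently. By the pigeonhole principle, they cannot all fail [BS, Lemma 2.5].

For Theorem A, we observe that the number of copies needed depends only on the *degree* of the obstructing extension. The copies can therefore be chosen before that extension is known. We first choose independent points $y_1,\dots,y_r\in T$, then a point $x\in\Sigma$, and only then decide which pair $(x,y_j)$ to use. This replaces the Chevalley–Weil theorem.

For Theorem B, we first construct maps with geometric monodromy $A_n$, allowing even ramification over $\infty$. The remaining obstruction is again an extension of the constants, now of degree at most two. We remove it by cancellation. A specialization of a first map carries a second copy of its obstruction. Adding that fibre to the set of poles gives a new map for which the two copies cancel.

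## 2. Proof of Theorem A

We use the following standard facts.

* Finite unions of strongly thin sets are strongly thin.
* A normal variety with a $K$-point is geometrically integral. Hence $X$, $Y$ and $X\times Y$ are normal and geometrically integral.
* A cover is étale exactly where it is unramified [EGA, 18.10.1]. Its ramification locus is thus the support of its sheaf of relative differentials. The branch locus is the image of the ramification locus.

Write $\Pi_V$ for the étale fundamental group of a geometrically integral variety $V$, based at a $\overline K$-point. A point $y\in V(K)$ gives a section $s_y\colon G_K\to\Pi_V$, defined up to conjugation by the geometric fundamental group. We fix a representative for each $y$. A finite étale cover of $V$ has a $K$-point over $y$ if and only if $s_y(G_K)$ has a fixed point on the corresponding $\Pi_V$-set.

In characteristic zero, the Künneth formula [SGA1, XIII.4.6] and the homotopy exact sequence [SGA1, IX.6.1] give
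$$\Pi_{X\times V}\cong\Pi_X\times_{G_K}\Pi_V. \tag{1}$$
Under (1), the section attached to $(x,y)$ is $(s_x,s_y)$.

As in [CDJLZ], we separate the ramified covers of $X\times Y$ into two kinds. Such a cover is of *type I* if its branch locus dominates $Y$, and of *type II* otherwise. Covers of type I are handled by a standard argument.

**Lemma 2.1.** *Let $\pi\colon Z\to X\times Y$ be of type I. There is a nonempty open $V\subseteq Y$ such that, for every $y\in V(K)$, the set $\{x\in X(K):(x,y)\in\pi(Z(K))\}$ is strongly thin in $X$.*

*Proof.* Let $Y'$ be the normalization of $Y$ in the algebraic closure of $K(Y)$ in $K(Z)$. Since $Z$ is normal, $Z\to Y$ factors through $Y'$. The generic fibre of $Z\to Y'$ is normal and geometrically integral of dimension $\dim X$. The ramification locus of $\pi$ dominates $Y$, and hence dominates $Y'$.

By constructibility [EGA, §9] and Chevalley's theorem, there is a nonempty open $V\subseteq Y$ over which $Y'$ is étale and which has the following property. For each $y'\in Y'$ over $V$, the fibre $Z_{y'}$ is normal, integral, of dimension $\dim X$, and meets the ramification locus.

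For $y\in V(K)$, the scheme $Z_y$ is the disjoint union of the $Z_{y'}$ with $y'$ over $y$. Each $Z_{y'}\to X$ is finite, and is surjective by dimension. It is ramified because relative differentials commute with base change. The set in the statement is the union of the images of the sets $Z_{y'}(K)$. ∎

The next lemma produces independent specializations.

**Lemma 2.2.** *Let $V\subseteq Y$ be nonempty and open, and put $N=\ker(\Pi_V\to\Pi_Y)$. Let $\beta\colon\Pi_V\to H$ be a continuous homomorphism to a finite group, and let $\Gamma$ be an open normal subgroup of $G_K$. Then*
$$\{y\in V(K):\beta(N)\not\subseteq\beta(s_y(\Gamma))\}$$
*is strongly thin in $Y$.*

*Proof.* Let $\Delta$ be the intersection of $\ker\beta$ with the preimage of $\Gamma$ in $\Pi_V$. It is open and normal. Put $W_y=s_y(G_K)\Delta$.

Suppose $N\subseteq W_y$, and write $\nu\in N$ as $\nu=s_y(\sigma)\tau$ with $\tau\in\Delta$. Since $\nu$ has trivial image in $G_K$, we have $\sigma\in\Gamma$. Also $\beta(\nu)=\beta(s_y(\sigma))$. Thus $\beta(N)\subseteq\beta(s_y(\Gamma))$.

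Every $y$ in the displayed set therefore satisfies $N\not\subseteq W_y$. The connected étale cover of $V$ corresponding to $W_y$ has a $K$-point over $y$. The normalization of $Y$ in this cover is ramified, since otherwise $N$ would act trivially on $\Pi_V/W_y$. Only finitely many subgroups contain $\Delta$, so only finitely many covers occur. ∎

Here is the pigeonhole argument of [BS], in the form we need.

**Lemma 2.3.** *Let $\beta_1,\dots,\beta_r\colon G_K\to H$ be homomorphisms. Put $\Gamma_1=G_K$ and $\Gamma_{j+1}=\Gamma_j\cap\ker\beta_j$. Suppose $I\subseteq\beta_j(\Gamma_j)$ for all $j\le r$. Then for every normal subgroup $M$ of $G_K$ of index less than $2^r$, there is a $j$ with $I\subseteq\beta_j(M)$.*

*Proof.* All the groups in the chain
$$G_K=M\Gamma_1\supseteq M\Gamma_2\supseteq\dots\supseteq M\Gamma_{r+1}$$
contain $M$, so the $r$ inclusions cannot all be strict. If $M\Gamma_j=M\Gamma_{j+1}$, then
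$$I\subseteq\beta_j(\Gamma_j)\subseteq\beta_j(M\Gamma_{j+1})=\beta_j(M).\qquad∎$$

*Proof of Theorem A.* Fix a proper closed subset $D\subset X\times Y$ and finitely many ramified covers $Z_i\to X\times Y$. We must find a point of $\Sigma\times T$ that lies outside $D$ and lifts to no $Z_i(K)$.

Choose a nonempty open $V\subseteq Y$ such that:

* Lemma 2.1 holds on $V$ for all the given covers of type I;
* all the given covers of type II are étale over $X\times V$;
* $D$ contains no fibre $X\times\{y\}$ with $y\in V$.

Put $N=\ker(\Pi_V\to\Pi_Y)$. Each $Z_i$ of type II gives a finite transitive $\Pi_{X\times V}$-set $\Omega_i$.

**Step 1: the group $1\times N$ has no fixed point on $\Omega_i$.** The map $\Pi_{X\times V}\to\Pi_{X\times Y}$ is surjective by normality. By (1), its kernel is $1\times N$. If this kernel acted trivially on $\Omega_i$, the restriction of $Z_i$ to $X\times V$ would extend to a finite étale cover of $X\times Y$. By uniqueness of normalization that cover would be $Z_i$, which is ramified. So $1\times N$ acts nontrivially. Its fixed set is stable under the transitive group $\Pi_{X\times V}$, and is therefore empty.

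**Step 2: choose many points of $Y$.** By (1), there are continuous homomorphisms to finite groups
$$\alpha\colon\Pi_X\to G,\qquad\beta\colon\Pi_V\to H$$
such that the kernel of $(\alpha,\beta)\colon\Pi_{X\times V}\to G\times H$ acts trivially on every $\Omega_i$. Fix $r\ge1$ with $2^r>|G|$.

The set $T\cap V(K)$ is not strongly thin in $Y$. By Lemma 2.2 we can successively choose $y_1,\dots,y_r\in T\cap V(K)$ such that the maps $\beta_j=\beta\circ s_{y_j}$ satisfy
$$\beta(N)\subseteq\beta_j\Big(\bigcap_{l<j}\ker\beta_l\Big).$$

**Step 3: choose one point of $X$.** For each $j$, consider the points $x\in X(K)$ such that $(x,y_j)$ lies in $D$ or lifts to a $K$-point of one of the covers of type I. By the choice of $V$, they form a strongly thin set. Choose $x\in\Sigma$ outside these $r$ sets.

**Step 4: choose the index.** The normal subgroup $M=\ker(\alpha\circ s_x)$ has index at most $|G|$ in $G_K$. Lemma 2.3 gives a $j$ with $\beta(N)\subseteq\beta_j(M)$. For every $\nu\in N$ there is thus a $\sigma\in G_K$ with
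$$\alpha(s_x(\sigma))=1,\qquad\beta(s_{y_j}(\sigma))=\beta(\nu).$$
The element $(s_x(\sigma),s_{y_j}(\sigma))$ then acts on each $\Omega_i$ exactly as $(1,\nu)$ does. By Step 1, the section attached to $(x,y_j)$ has no fixed point on any $\Omega_i$. So $(x,y_j)$ lifts to no $K$-point of a cover of type II. By Step 3, it is the required point. ∎

## 3. Proof of Theorem B

Put $F=K(C)$ and fix a nonconstant $x\in F$. For a closed point $P$, let $K_P$ be its residue field, and put $m_P=\operatorname{ord}_P(dx)$. Call a finite set $S$ of closed points *admissible* if it contains every $P$ with $m_P\ne0$. Such a set contains the poles of $x$, so it is nonempty.

### 3.1. Geometric monodromy

Producing odd ramification by making $df$ a square is a known device; see [AP] and [Fr], and Mestre [Me] in genus zero. We impose this condition only on the affine curve $C\setminus S$. There it can be solved over $K$ by linear algebra.

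**Proposition 3.1.** *Let $S$ be admissible. There is a bound $B$ with the following property. Let $(e_P)_{P\in S}$ be integers with $e_P\ge B$ and $e_P\equiv m_P+1\pmod2$. Then there are $f,h\in F$ such that:*

1. *$df=h^2dx$;*
2. *the polar divisor of $f$ is $\sum_{P\in S}e_PP$;*
3. *the geometric monodromy group of $f$ is $A_n$, where $n=\sum_{P\in S} e_P\deg P$.*

*Proof.* Let $U=C\setminus S$ and $R=\mathcal O(U)$. Then $x\in R$ and $dx$ generates $\Omega^1_U$, so $\partial=d/dx$ is a derivation of $R$. The $K$-vector space
$$\mathcal H=R/\partial R\cong H^1_{\rm dR}(U/K)$$
is finite-dimensional. Let $\varepsilon_1,\dots,\varepsilon_s$ be a basis, and write $[w]$ for the class of $w\in R$. Note that $[p]=0$ for every $p\in K[x]$.

**Step 1: the linear map**
$$\mu\colon R\to\mathcal H^{s+1},\qquad w\mapsto([w],[xw],\dots,[x^sw])$$
**is surjective.** Integration by parts gives $[x^i\partial^jw]=(-1)^j[w\,\partial^j(x^i)]$. This is zero for $i<j$, and equals $(-1)^jj!\,[w]$ for $i=j$. Adding an element of $\partial^jR$ therefore lets us prescribe coordinate $j$ without changing the earlier coordinates. Do this for $j=0,\dots,s$ in turn.

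**Step 2: there is a $\theta\in\ker\mu$ with $F=K(x,\theta)$.** There are finitely many fields $E$ with $K(x)\subseteq E\subsetneq F$. For each of them, $R/(R\cap E)$ is a nonzero torsion-free $K[x]$-module, so it has infinite dimension over $K$. Since $\ker\mu$ has finite codimension in $R$, it is not contained in $E$. A vector space over an infinite field is not a finite union of proper subspaces, so $\theta$ exists.

For any $w\in R$, each such $E$ contains $w+c\theta$ for at most one $c\in K$. Hence $F=K(x,w+c\theta)$ for all but finitely many $c$.

**Step 3: solve the quadratic equations.** Fix a finite-dimensional subspace $W\subset R$ that contains $1,x,\dots,x^s,\theta$ and satisfies $\mu(W)=\mathcal H^{s+1}$. Put
$$a_P=(e_P+m_P+1)/2.$$
Take $B\ge3$ so large that $e_P\ge B$ forces $a_P$ to exceed both twice the genus of $C$ and the pole order at $P$ of every element of $W$. By Riemann–Roch there is an $h_0\in R$ with a pole of order exactly $a_P$ at each $P\in S$. Every element of $h_0+W$ has these same pole orders.

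By the choice of $W$ and Step 2, there is an $h_1\in h_0+W$ with
$$\mu(h_1)=(0,\varepsilon_1,\dots,\varepsilon_s),\qquad F=K(x,h_1).$$
Write $[h_1^2]=-2\sum_{i=1}^sc_i\varepsilon_i$ with $c_i\in K$. Put $p=\sum_{i=1}^sc_ix^i$ and $\varphi=h_1+p$. Then $\varphi\in h_0+W$, $F=K(x,\varphi)$, and
$$[\varphi]=0,\qquad[\varphi^2]=[h_1^2]+2\sum_ic_i[x^ih_1]+[p^2]=0.$$

Choose $g_1,g_2\in R$ with $dg_1=\varphi\,dx$ and $dg_2=\varphi^2dx$. For $c\in K$ put
$$f_c=g_2-2cg_1+c^2x,\qquad\text{so that}\qquad df_c=(\varphi-c)^2dx.$$
At $P\in S$ this differential has order $-2a_P+m_P=-e_P-1$. So $f=f_c$ and $h=\varphi-c$ satisfy properties 1 and 2.

**Step 4: separate the critical values.** Put $v=g_2-2\varphi g_1+\varphi^2x\in R$. Direct differentiation gives
$$dv=2(\varphi x-g_1)\,d\varphi,\qquad d(\varphi x-g_1)=x\,d\varphi.$$
Thus $d^2v/d\varphi^2=2x$. The derivation $d/d\varphi$ preserves every intermediate field of the finite separable extension $F/K(\varphi)$. It follows that $x\in K(\varphi,v)$, and hence $F=K(\varphi,v)$.

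The map $(\varphi,v)\colon U\to\mathbb A^2$ is therefore birational onto its image. So it is injective on $U(\overline K)\setminus J$ for some finite set $J$. Choose $c\in K$ that is neither in $\varphi(J)$ nor a critical value of $\varphi$.

The critical points of $f_c$ in $U(\overline K)$ are the zeros of $\varphi-c$. These zeros are simple, so $f_c$ has ramification index $3$ at each of them. At these points $f_c$ and $v$ take the same value. By the choice of $c$, the critical values are pairwise distinct.

**Step 5: identify the group.** We have $U=f_c^{-1}(\mathbb A^1)$. By Step 4, each nontrivial inertia group over $\mathbb A^1_{\overline K}$ is generated by a $3$-cycle. These inertia groups generate the geometric monodromy group, because $\mathbb A^1_{\overline K}$ is simply connected. That group is transitive since $C$ is geometrically integral. Finally, a transitive subgroup of $S_n$ generated by $3$-cycles is $A_n$ (see, for example, the 3-cycle Lemma in [Fr, §2.2]). ∎

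### 3.2. The constant field obstruction

All discriminants below are taken modulo squares. Let $f$ be as in Proposition 3.1, and write $t=f$. The discriminant of $F/K(t)$ becomes a square in $\overline K(t)$. It is therefore represented by a unique class
$$\delta(f)\in K^\times/K^{\times2}.$$
The arithmetic monodromy group contains $A_n$, and it equals $A_n$ if and only if $\delta(f)=1$.

Every unramified rational fibre carries a copy of this class. Indeed, $R=\mathcal O(C\setminus S)$ is a free $K[t]$-module whose discriminant has the form $\delta(f)q(t)^2$ with $q\in K[t]$. If $a\in K$ is not a branch point, then $q(a)\ne0$. Reducing modulo $t-a$ gives
$$\prod_{Q\in f^{-1}(a)}\operatorname{disc}(K_Q/K)=\delta(f). \tag{2}$$

We next compute $\delta(f)$ from the poles. For each closed point $P$ fix a uniformizer $z=z_P$. Identify the completion $F_P$ with $K_P((z))$, and write
$$dx=(b_Pz^{m_P}+\cdots)\,dz,\qquad b_P\in K_P^\times.$$
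Define $\lambda_P\in K^\times/K^{\times2}$ by
$$\lambda_P=\begin{cases}\operatorname{disc}(K_P/K)&\text{if }m_P\text{ is even},\\ N_{K_P/K}(b_P)&\text{if }m_P\text{ is odd}.\end{cases}$$
These classes do not depend on $S$ or $f$. For a finite set $S$ of closed points, put $\lambda(S)=\prod_{P\in S}\lambda_P$.

**Lemma 3.2.** *In Proposition 3.1, suppose that every $e_P$ is a perfect square. Then $\delta(f)=\lambda(S)$.*

*Proof.* Put $u=1/t$. Then $F\otimes_{K(t)}K((u))=\prod_{P\in S}F_P$.

Fix $P\in S$ and write $e=e_P$. Let $\gamma,\eta\in K_P^\times$ be the leading coefficients of $f$ and $h$ at $P$. From $df=h^2dx$ we get
$$-e\gamma=\eta^2b_P.$$
Since $e$ is a square, $-\gamma$ and $b_P$ agree modulo squares.

A power series with constant term $1$ has an $e$-th root. So there is a uniformizer $\varpi$ with $f=\gamma\varpi^{-e}$. Thus $F_P$ is generated over $K_P((u))$ by a root of the Eisenstein polynomial $X^e-\gamma u$, whose discriminant is
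$$\mathfrak d=(-1)^{e(e-1)/2}e^e(-\gamma u)^{e-1}.$$
As $e$ is a square, $e\equiv0$ or $1\pmod4$, and $(-1)^{e(e-1)/2}e^e$ is a square. Modulo squares, $\mathfrak d$ is therefore $1$ if $e$ is odd, and $b_Pu$ if $e$ is even.

The tower formula for discriminants reads
$$\operatorname{disc}\big(F_P/K((u))\big)=\operatorname{disc}(K_P/K)^e\,N_{K_P((u))/K((u))}(\mathfrak d).$$
Since $e\equiv m_P+1\pmod2$, this equals $\lambda_P$ if $e$ is odd, and $\lambda_Pu^{\deg P}$ if $e$ is even.

Multiplying over $S$, we find that $\delta(f)$ equals $\lambda(S)$ times a power of $u$, modulo squares in $K((u))$. Taking leading coefficients proves the lemma. ∎

### 3.3. Cancelling the obstruction

*Proof of Theorem B.* Choose an admissible set $S_0$. There are arbitrarily large squares of either parity. So Proposition 3.1 and Lemma 3.2 give a function $f_0$ with set of poles $S_0$ and with $\delta(f_0)=\lambda(S_0)$.

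Let $a\in K$ be a point over which $f_0$ is unramified, and let $S_1=f_0^{-1}(a)$. This set is disjoint from $S_0$, so $m_Q=0$ for all $Q\in S_1$. By (2),
$$\lambda(S_1)=\delta(f_0)=\lambda(S_0).$$
The admissible set $S=S_0\sqcup S_1$ therefore satisfies $\lambda(S)=\lambda(S_0)^2=1$.

Apply Proposition 3.1 to $S$, with the same $x$, taking for the $e_P$ sufficiently large squares of the required parities. The resulting function $f$ has geometric monodromy $A_n$. By Lemma 3.2 it has $\delta(f)=1$, so its arithmetic monodromy is also $A_n$. The degree $n=\sum e_P\deg P$ can be made arbitrarily large. ∎

**Remark.** Unlike over $\mathbb C$, one cannot obtain all large degrees, or even all large multiples of the index of $C$. On a real conic without real points, an unramified real fibre of a map of degree $n$ has discriminant $(-1)^{n/2}$. Alternating arithmetic monodromy thus forces $4\mid n$, although the index is $2$.

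## 4. Proof of Theorem C

The deduction follows the pattern of [FV] and [Fr]. We use these published results.

* **(a)** An algebraic extension $L$ of an infinite field $K$ is PAC if every geometrically integral affine plane curve over $K$ has an $L$-point [FJ, Theorem 11.2.3]. Algebraic extensions of PAC fields are PAC [FJ, Corollary 11.2.5].
* **(b)** A proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian (Weissauer; [FJ, Theorem 13.9.1]).
* **(c)** A countable Hilbertian PAC field of characteristic zero has absolute Galois group $\widehat F_\omega$ [FV].
* **(d)** Every $A_n$ has a regular realization over $\mathbb Q(t)$ (Hilbert; [Se, §4.5]). Hence it is a Galois group over every Hilbertian field of characteristic zero.

**Construction of $L$.** Enumerate the geometrically integral affine plane curves over $K$ as $C_1,C_2,\dots$. Theorem B gives integers $5\le n_1<n_2<\cdots$ and, on the smooth projective model of each $C_i$, a function $f_i$ of degree $n_i$ with monodromy $A_{n_i}$ over $K$.

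Since $K$ is Hilbertian, there are infinitely many $a\in K$ for which the splitting field of $f_i^{-1}(a)$ has group $A_{n_i}$. Choose such an $a$ so that the fibre avoids the finitely many points where the birational map to $C_i$ is undefined. Call the splitting field $L_{n_i}$. Then $C_i(L_{n_i})\ne\emptyset$.

For each remaining $n\ge5$, use (d) to choose a Galois extension $L_n/K$ with group $A_n$. Let $L$ be the compositum of all the $L_n$. By (a), $L$ is PAC, and so is its algebraic extension $K^{\rm alt}$.

**The Galois group.** Distinct Galois extensions with nonabelian finite simple groups form a linearly disjoint family. This follows by induction, since every normal subgroup of a finite product of such groups is a subproduct. Hence
$$\operatorname{Gal}(L/K)\cong\prod_{n\ge5}A_n,$$
and $\operatorname{Gal}(K^{\rm alt}/K)$ is also a direct product of nonabelian finite simple groups.

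Choose a generating pair $\sigma_n,\tau_n$ for each $A_n$. A subgroup of a finite product of pairwise nonisomorphic finite simple groups that surjects onto each factor is the whole product, by Goursat's lemma. So $(\sigma_n)_n$ and $(\tau_n)_n$ topologically generate $\operatorname{Gal}(L/K)$. A finitely generated profinite group has finitely many open subgroups of each index, so $L/K$ is small.

**Freeness.** Let $E$ be either $L$ or $K^{\rm alt}$. Let $E_0$ be the fixed field of one simple direct factor of $\operatorname{Gal}(E/K)$. Then $E_0/K$ is Galois, and $E/E_0$ is a proper finite extension. By (b), $E$ is Hilbertian. It is also countable and PAC, so (c) gives $G_E\cong\widehat F_\omega$. ∎

**Remark.** For $K=\mathbb Q$, two generators is optimal. A procyclic Galois extension of $\mathbb Q$ lies in $\mathbb Q^{\rm ab}$, which is not PAC by a theorem of Frey [FJ, Corollary 11.5.7]. By (a), none of its subfields is PAC.

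## References

[AP] M. Artebani, G. P. Pirola, *Algebraic functions with even monodromy*, Proc. Amer. Math. Soc. 133 (2005).

[BS] L. Bary-Soroker, *On the characterization of Hilbertian fields*, Int. Math. Res. Not. (2008).

[BFP1] L. Bary-Soroker, A. Fehm, S. Petersen, *On varieties of Hilbert type*, Ann. Inst. Fourier 64 (2014).

[BFP3] L. Bary-Soroker, A. Fehm, S. Petersen, *Hilbert properties under base change in small extensions*, arXiv:2312.16219.

[CDJLZ] P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo, U. Zannier, *On the distribution of rational points on ramified covers of abelian varieties*, Compos. Math. 158 (2022).

[CZ] P. Corvaja, U. Zannier, *On the Hilbert property and the fundamental group of algebraic varieties*, Math. Z. 286 (2017).

[EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique IV*, Publ. Math. IHÉS (1964–1967).

[Fr] M. D. Fried, *Alternating groups and moduli space lifting invariants*, Israel J. Math. 179 (2010); arXiv:math/0611591.

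[FJ] M. D. Fried, M. Jarden, *Field Arithmetic*, 3rd ed., Springer, 2008.

[FV] M. D. Fried, H. Völklein, *The embedding problem over a Hilbertian PAC-field*, Ann. of Math. 135 (1992).

[Ja] A. Javanpeykar, *Hilbert irreducibility for varieties with a nef tangent bundle*, arXiv:2204.12828.

[Lu] C. Luger, *Products of varieties with many integral points*, arXiv:2401.05203.

[MV] K. Magaard, H. Völklein, *The monodromy group of a function on a general curve*, Israel J. Math. 141 (2004).

[Me] J.-F. Mestre, *Extensions régulières de $\mathbb Q(T)$ de groupe de Galois $\tilde A_n$*, J. Algebra 131 (1990).

[Pe] S. Petersen, *Fibration theorems for varieties with the weak Hilbert property*, arXiv:2510.24479.

[Se] J.-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, 1992.

[SGA1] A. Grothendieck et al., *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224, Springer, 1971.
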